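\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ls}{\mathscr{L}}
\newcommand{\pa}{\partial}
\newcommand{\vep}{\varepsilon}

\title[Non-radial blowup for the Keller-Segel system]{Non-radial blowup profiles for the Keller-Segel system in dimensions $3$ and higher}
\author{Claude}
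\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the parabolic-elliptic Keller-Segel system in $\Rb^d$, $d\ge3$, we construct Type I blowup at a single point with a non-radial final profile
$$u(x,T)\sim U(x/|x|)\,|x|^{-\frac{dk}{d+k}},\qquad k>\tfrac{2d}{d-2}\ \text{ even}.$$
Near the radial state, all even spherical harmonics of $\log U$ up to degree $k$ can be prescribed, except those of degree two. Already for $d=3$, point singularities therefore come in families of arbitrarily large dimension. In high dimensions $U$ can be arbitrarily far from a constant. Among outgoing profiles, we determine exactly which ones occur at a scale $(T-t)^\beta$ with $\beta<1/2$. Finally, we prove that all these solutions, and the Type I-Log solutions of Nguyen, Nouaili and Zaag, are stable with finite codimension under perturbations without symmetry.
\end{abstract}
\maketitle

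\section{Introduction.}
We consider the Keller-Segel system
\begin{equation}\label{KS}
\pa_t u=\Delta u-\nabla\cdot(u\nabla\Kc_u),\qquad \nabla\Kc_u=-\frac1{|\Sb|}\frac{x}{|x|^d}*u,\qquad x\in\Rb^d,\ d\ge3,
\end{equation}
where $\Sb$ is the unit sphere, so that $-\Delta\Kc_u=u$. It models chemotactic aggregation \cite{KS} and overdamped gravitational collapse \cite{BCKSV}. Blowup at time $T$ is of Type I if $(T-t)\|u(t)\|_\infty$ stays bounded, and of Type II otherwise. The question behind this paper is whether a solution that blows up at an isolated point must become round as it does so.

\subsection{What is known}\

\smallskip\noindent\textbf{The nonlinear heat equation:} Besides its stable regime \cite{BK,MZ}, the equation $\pa_tu=\Delta u+u^2$ has flat regimes in which
$$(T-t)\,u\big((T-t)^{1/k}\xi,t\big)\to\frac1{1+P(\xi)},$$
with $P$ a form (a homogeneous polynomial) of even degree $k\ge4$; see \cite{HV,Vel,BK,Ama}. There the profile equation is an ODE on each ray, so non-radial profiles are explicit.

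\smallskip\noindent\textbf{The Keller-Segel system:} For radial solutions the partial mass solves a local equation, and several mechanisms are known. Backward self-similar solutions were found in \cite{HMV,BCKSV,NWZ}, and their radial stability was studied in \cite{GS,CZ}. Type II blowup occurs through collapsing spheres \cite{CGMN} and, for $d\ge11$, through concentration of a steady state (see \cite{HQSW} and its references). Radial Type I blowup is asymptotically self-similar \cite{GMS}, and final profiles of radially decreasing solutions are described in \cite{SW,BZ,CS}.

Closest to our work are two radial constructions in which diffusion is of lower order. Nguyen, Nouaili and Zaag \cite{NNZ} obtained blowup at a logarithmically corrected scale for $d=3,4$. Liu, Wang and Zhou \cite{LWZ} obtained blowup at the scales $(T-t)^{1/3+1/k}$, $k\ge8$ even, for $d=3$. Both papers leave non-radial perturbations open.

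Without radial symmetry, stability of radial self-similar solutions in $\Rb^3$ was proved in \cite{LZ,LSZ}, and Type II blowup along circles was constructed in \cite{HNS,BDPM}. In these works the local profile is still radial, about a point or in the plane normal to the circle. To our knowledge, no point singularity with a non-radial profile was known for $d\ge3$.

\subsection{Main results}
We set
$$\ell=\frac d{d-2},\quad p=d-1,\quad X^n=W^{n,p}(\Rb^d),\quad X^\infty=\bigcap_nX^n,\quad X_*=L^p\cap C^{1/2}_b .$$
Since $d/2<p<d$, we have $X^2\subset X_*$ and, for $0<\alpha<1$,
\begin{equation}\label{pot}
\|\nabla\Kc_f\|_\infty+\|\nabla^2\Kc_f\|_\infty\le C_\alpha\big(\|f\|_p+\|f\|_{C^\alpha_b}\big),\qquad\|\nabla^2\Kc_f\|_{X^n}\le C_n\|f\|_{X^n}.
\end{equation}
By Duhamel's formula, \eqref{KS} is locally well posed in $X^n$ for $n\ge2$. The solution lies in $X^\infty$ for $t>0$, exists as long as it is bounded, and preserves nonnegativity and mass. All solutions below are of this kind.

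If $\Delta u$ is dropped, then $(T-t)^{-1}F(x/(T-t)^\beta)$ is a solution exactly when
\begin{equation}\label{prof}
V\cdot\nabla F=F^2-F,\qquad V=\beta\xi+\nabla\Kc_F .
\end{equation}
We always write $\gamma=1/\beta$. Let $\Hc_j$ be the space of spherical harmonics of degree $j$. For even $k\ge4$, put
$$\Yc_k=\Hc_0\oplus\Hc_4\oplus\Hc_6\oplus\dots\oplus\Hc_k .$$

\begin{theorem}[Non-radial blowup]\label{th1}
Let $d\ge3$, let $k>2\ell$ be even, and let $\beta=\frac1d+\frac1k$. For every sufficiently small $Y\in\Yc_k$ there is a nonnegative $u_0\in C_c^\infty(\Rb^d)$ whose solution blows up at a finite time $T$, only at the origin, in the following way.
\begin{itemize}
\item[(i)] \textup{(Intermediate profile)} For some $\delta>0$,
$$\sup_{\xi\in\Rb^d}\big|(T-t)\,u\big((T-t)^\beta\xi,t\big)-F(\xi)\big|=O\big((T-t)^\delta\big).$$
Here $F$ is a smooth positive solution of \eqref{prof}, and $F=1-P+o(|\xi|^k)$ near $0$ for a positive definite form $P$ of degree $k$.
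\item[(ii)] \textup{(Final profile)} As $t\to T$, $u(t)\to u^*$ locally uniformly in $\Rb^d\setminus\{0\}$. There is a continuous $U>0$ on $\Sb$ such that
$$u^*(x)\sim U(x/|x|)\,|x|^{-\gamma}\quad\text{as }x\to0 .$$
\item[(iii)] \textup{(Prescribed shape)} The orthogonal projection of $\log(k\beta U)$ onto $\Yc_k$ is $Y$, and $\log(k\beta U)=Y+O(|Y|^2)$ uniformly on $\Sb$.
\end{itemize}
\end{theorem}

\begin{theorem}[Large anisotropy in high dimensions]\label{th2}
Fix an even $k\ge4$ and $M\ge1$. There are $d_0$ and $C$ such that the following holds for $d\ge d_0$ and $\beta=\frac1d+\frac1k$. Let $P$ be a form of degree $k$ with $M^{-1}\le P\le M$ on $\Sb$, invariant under a subgroup of $O(d)$ that acts irreducibly. Then some nonnegative $u_0\in C_c^\infty$ gives a solution that blows up only at the origin and satisfies \textup{(i)} and \textup{(ii)} with this $P$. Moreover $|UP-1|\le Cd^{-1/4}$ on $\Sb$.
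\end{theorem}

For example, $P=|\xi|^4+(M-1)\sum_i\xi_i^4$ gives $\max U/\min U\to M$ as $d\to\infty$. Both theorems rest on a general criterion.

\begin{definition}
Let $\beta\in(\frac1d,\frac12]$. A positive function $F\in X_*$ is \emph{outgoing} if $V=\beta\xi+\nabla\Kc_F$ satisfies $\nabla V\ge c_0I$ on $\Rb^d$ for some $c_0>0$. An outgoing $C^1$ solution of \eqref{prof} is a \emph{profile}. It is a \emph{smooth profile} if it lies in $X^\infty$.
\end{definition}

\begin{theorem}[Selection of the profiles]\label{th3}
Let $\beta\in(\frac1d,\frac12)$ and let $F$ be outgoing. There is a solution of \eqref{KS} with
$$(T-t)\,u\big((T-t)^\beta\,\cdot\,,t\big)\to F\quad\text{in }X_*\text{ as }t\to T$$
if and only if $F$ is a smooth profile. In that case there are positive even integers $k_1,\dots,k_d$ such that
$$\beta=\frac1d\Big(1+\frac1{k_1}+\dots+\frac1{k_d}\Big).$$
\end{theorem}

To state the stability result we recall \cite[Theorem 1.1]{NNZ}. For $d=3,4$ there is a radial solution $\bar u$, blowing up at a time $T$, such that
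\begin{equation}\label{nnz}
(T-t)\,\bar u\big(\lambda(T-t)\xi,t\big)\to F_{\log}(\xi)\ \text{ uniformly in }\xi,\qquad\lambda(\tau)=\tau^{\frac12}|\log\tau|^{\frac1{2\ell}} .
\end{equation}
Here $F_{\log}=dQ+rQ'$, where $r=|\xi|$ and $1-dQ=c_\ell r^{2\ell}Q^\ell$ for an explicit $c_\ell>0$. The initial datum of $\bar u$ is a rescaling of $F_{\log}$ plus a function in $C_c^\infty$ \cite[Section 3.4]{NNZ}. By translating time we may take $T$ as small as we wish. We distinguish two cases.
\begin{itemize}
\item[(P)] $\beta<\frac12$, $F$ is any smooth profile, $\lambda(\tau)=\tau^\beta$, and $\bar w=F$.
\item[(L)] $d\in\{3,4\}$, $\beta=\frac12$, $F=F_{\log}$, $\lambda$ is as in \eqref{nnz}, and $\bar w$ is the rescaled solution in \eqref{nnz}.
\end{itemize}

\begin{theorem}[Stability without symmetry]\label{th4}
In both cases there are $N\in\mathbb N$, constants $\delta,\mu_0,C>0$ and a finite-dimensional space $Z\subset C_c^\infty(\Rb^d)$ with the following property. Let $0<\mu\le\mu_0$, let $T$ be small depending on $\mu$, and let $\|w_0-F\|_{X^N}\le\mu$. Then there is $\zeta\in Z$ with $\|\zeta\|_{X^N}\le C\mu$ such that the solution with
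$$u_0(x)=T^{-1}(w_0+\zeta)\big(x/\lambda(T)\big)$$
exists on $[0,T)$ and satisfies
$$\big\|(T-t)\,u\big(\lambda(T-t)\,\cdot\,,t\big)-\bar w\big\|_{X^N}=O\big((T-t)^\delta\big).$$
If $w_0$ is nonnegative and integrable, then $u\ge0$, the origin is the only blowup point, and $u(t)\to u^*$ locally uniformly away from it. As $x\to0$,
$$u^*(x)\sim\frac{U(x/|x|)}{|x|^\gamma}\ \text{ in case \textup{(P)}},\qquad u^*(x)\sim(d-2)\Big(\frac2{c_\ell}\Big)^{\frac1\ell}\frac{|\log|x||^{\frac1\ell}}{|x|^2}\ \text{ in case \textup{(L)}},$$
where $U(\theta)=\lim_{r\to\infty}r^\gamma F(r\theta)$.
\end{theorem}

\begin{remark}[New blowup profiles]
In Theorem \ref{th1}, $U$ is non-constant whenever $Y$ is. Two of these singularities are related by scaling and an orthogonal map only if their parameters $Y$ are related by that map, up to an additive constant. For $d=3$ we have $\dim\Yc_k=\binom{k+2}2-5$, which equals $40$ for $k=8$. So no finite-dimensional family contains all the Type I singularities. The case $d=3$, $Y=0$ gives the radial profiles of \cite{LWZ}.

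The absence of $\Hc_2$ has no analogue for the heat equation. If a smooth profile satisfies $F=1-P+o(|\xi|^k)$ with $P$ positive definite, evaluate the degree $k$ part of \eqref{prof} on the eigenvectors of $\nabla V(0)$. This gives $\nabla V(0)=I/k$, so the traceless part of $\nabla^2\Kc_F(0)$ must vanish. These are $\dim\Hc_2$ nonlocal conditions on $F$.
\end{remark}

\begin{remark}[Co-dimensional stability]
Case (L) of Theorem \ref{th4} proves the non-radial finite-codimensional stability expected in \cite[Remark 1.3]{NNZ}. Since the difference from $\bar w$ decays like a power of $T-t$, the inner expansion of \cite{NNZ} holds for $u$ too. We do not compute $\dim Z$. The count proposed in \cite{NNZ} is thus neither confirmed nor refuted here.
\end{remark}

\begin{remark}[What remains open]
In a fixed low dimension we only reach profiles close to radial ones. Theorem \ref{th3} says nothing about limits that are not outgoing, and we do not know whether unequal $k_i$ occur.
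\end{remark}

\subsection{Strategy of the analysis}\

\smallskip\noindent- \textit{The profile equation on a cylinder:} We write $1/F-1=(1/F_0-1)e^g$, with $F_0$ radial. In the variables $z=\log|\xi|$ and $\theta\in\Sb$, equation \eqref{prof} becomes a nonlocal transport equation for $g$. The value of $g$ at $z=+\infty$ determines $U$. Its value at $z=-\infty$ must come from a polynomial for $F$ to be smooth. We prescribe the low harmonics at $+\infty$ and constrain the high ones at $-\infty$.

\smallskip\noindent- \textit{Non-degeneracy:} The nonlocal term is not small, and the main point is to invert the linearized problem for all $d$ and $k$ (Lemma \ref{nondeg}). We use a hidden cooperative system for degrees $4\le j\le k$, a Hardy inequality for $j=2$, and a contraction estimate for $j>k$. In high dimensions the nonlocal term is small, and Schauder's theorem applies.

\smallskip\noindent- \textit{Control of the flow:} An outgoing field damps high derivatives. This leaves finitely many non-decaying modes, which are handled by a topological argument as in \cite{BK,MZ}. We follow here the scheme of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for viscous implosion; see also \cite{CGSS}, and \cite{LZ,LWZ} for \eqref{KS}. The same damping forces every outgoing limit to be smooth. Selection by smoothness is familiar from Burgers' equation \cite{CGM}.

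\smallskip
Section \ref{s2} constructs the profiles. Section \ref{s3} sets up the linearized problem and the bootstrap regime. Section \ref{s4} closes the estimates and proves the theorems.

\section{Construction of the blowup profiles}\label{s2}

\subsection{General properties}
Let $F$ be a profile, $h=1/F-1$, and $\Phi_t$ the flow of $V$. Equation \eqref{prof} reads $V\cdot\nabla h=h$. Hence
\begin{equation}\label{flow}
h\circ\Phi_t=e^th,\qquad|\nabla\Phi_{-t}|\le e^{-c_0t}\quad(t\ge0).
\end{equation}
We will often use Leibniz's rule in the form
\begin{equation}\label{leib}
\nabla^n(V\cdot\nabla f)=V\cdot\nabla\nabla^nf+\mathcal D\,\nabla^nf+\sum_{i=1}^{n-1}\nabla^{i+1}V*\nabla^{n-i}f .
\end{equation}
Here $*$ denotes a bilinear contraction, and $\mathcal D$ is the sum of the actions of $\nabla V$ on the $n$ indices. For the Euclidean norm on tensors, $\mathcal D\ge nc_0$. We also note that $d\beta/p\le3/4$.

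\begin{lemma}\label{gen}
Let $F$ be a profile.
\begin{itemize}
\item[(i)] $V$ has a unique zero $\xi_0$. We have $F(\xi_0)=1$ and $F<1$ elsewhere. As $r\to\infty$, $r^\gamma F(r\theta)$ converges uniformly to a continuous function $U>0$.
\item[(ii)] If $F$ is smooth, then $d\beta=1+\sum_i1/k_i$ with positive even integers $k_i$.
\item[(iii)] If $\xi_0=0$, $\nabla V(0)=I/k$, and $h=P+o(|\xi|^k)$ for a form $P$ of degree $k$, then $F$ is smooth.
\end{itemize}
\end{lemma}

\begin{proof}
(i) $V$ is the gradient of a uniformly convex function. So it has one zero, and every other trajectory goes to infinity, where $F\to0$. By \eqref{flow}, $h(\xi_0)=0$ and $h>0$ elsewhere. Next,
$$\Big|\frac d{dt}\Phi_{-t}(e^{\beta t}\eta)\Big|=\big|\big(\nabla\Phi_{-t}\,\nabla\Kc_F\big)(e^{\beta t}\eta)\big|\le Ce^{-c_0t}.$$
Thus $\Phi_{-t}(e^{\beta t}\eta)$ converges uniformly to some $\Omega(\eta)=\eta+O(1)$, and $e^{-t}h(e^{\beta t}\eta)\to h(\Omega(\eta))$ locally uniformly. This limit is continuous, homogeneous of degree $\gamma$, and positive for large $\eta$. Its reciprocal on $\Sb$ is $U$.

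(ii) Let $\alpha_i>0$ be the eigenvalues of $\nabla V(\xi_0)$ and $S=\sum\alpha_i\xi_i\pa_i$. By Sternberg's normal form theorem for sources \cite{St}, there are smooth coordinates centred at $\xi_0$ in which $V=S+S_1$, where $S_1$ is a polynomial field that commutes with $S$ and vanishes to second order. Each eigenspace of $S$ on polynomials is finite-dimensional, and $S_1$ acts nilpotently on it. So the Taylor series of $h$ is a polynomial $\hat h$ with $S\hat h=\hat h=V\cdot\nabla\hat h$. The difference $h-\hat h$ is flat and equals $e^t(h-\hat h)\circ\Phi_{-t}$, so it vanishes. Since $h>0$ on each punctured axis, $\hat h$ contains a monomial $\xi_i^{k_i}$ with $k_i$ even and $k_i\alpha_i=1$. Finally, $\sum\alpha_i=\nabla\cdot V(\xi_0)=d\beta-1$.

(iii) Suppose $F\in C^{n-1,1/2}_{loc}$, which holds for $n=1$. Then $V\in C^{n,1/2}_{loc}$ by Schauder's estimates. On a small ball $\mathbb B$ about $0$ we have $\nabla V\ge\frac3{4k}I$. Differentiating the flow equation and applying Gronwall's lemma gives
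$$\|\Phi_{-t}\|_{C^{n,1/2}(\mathbb B)}\le Ce^{-\frac{3t}{4k}}.$$
The field $W=V-\xi/k$ satisfies $W(0)=0$ and $\nabla W(0)=0$. The chain rule therefore gives
$$\|W\circ\Phi_{-t}\|_{C^{n,1/2}(\mathbb B)}\le C\|\Phi_{-t}\|_{C^{n,1/2}(\mathbb B)}^{3/2}\le Ce^{-\frac{9t}{8k}}.$$
Since $\pa_t(e^{t/k}\Phi_{-t})=-e^{t/k}W\circ\Phi_{-t}$, the limit
\begin{equation}\label{Psi}
\Psi=\lim_{t\to\infty}e^{t/k}\Phi_{-t}
\end{equation}
exists in $C^{n,1/2}(\mathbb B)$. Letting $t\to\infty$ in $h=e^th\circ\Phi_{-t}$ yields $h=P\circ\Psi$ on $\mathbb B$. By \eqref{flow}, $F\in C^{n,1/2}_{loc}(\Rb^d)$. By induction $F\in C^\infty$.

We now show by induction on $n$ that $G=|\nabla^nF|\in L^q$ for all $q\in[p,\infty)$. This is clear for $n=0$. By \eqref{leib},
$$V\cdot\nabla\nabla^nF+(\mathcal D+1-2F)\nabla^nF=R_n,$$
where $R_n$ is a sum of terms $\nabla^i\nabla^2\Kc_F*\nabla^{n-i}F$ with $1\le i\le n-1$. So $R_n\in L^q$ by the induction hypothesis and the Calder\'on-Zygmund inequality. Let $\vartheta_L$ be a radially nonincreasing cut-off at a large scale $L$, so that $V\cdot\nabla\vartheta_L\le0$. Testing with $\vartheta_LG^{q-2}\nabla^nF$ gives
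$$\int\vartheta_L\big(\tfrac14-2F\big)G^q\le\int\vartheta_L|R_n|G^{q-1}.$$
Since $F\to0$ at infinity and $G$ is locally bounded, $G\in L^q$.
\end{proof}

\subsection{The radial profiles}
Let $k\ge2\ell$ and $\beta=\frac1d+\frac1k$. Write $r=|\xi|=e^z$, and let a prime denote $\pa_z$. Define $y=y(z)\in(0,1)$ by $r^k=y(1-y)^{-k\beta}$, and set
$$\omega=\frac1k+\frac yd,\qquad F_0=\frac{1-y}{k\omega},\qquad h_0=\frac1{F_0}-1=\frac{k\beta y}{1-y},\qquad m=F_0(1-F_0).$$
Direct differentiation gives
\begin{equation}\label{id}
y'=\frac{y(1-y)}\omega=\frac{k\omega m}\beta,\qquad\omega'+d\omega=1+\frac dk-F_0,\qquad\omega F_0'=-m,\qquad1-F_0=\frac{\beta y}\omega .
\end{equation}
The second identity says that $\beta\xi+\nabla\Kc_{F_0}=\omega\xi$, and the third is then \eqref{prof}. The eigenvalues $\omega$ and $\omega+\omega'$ of $\nabla(\omega\xi)$ are at least $1/k$. So $F_0$ is a profile, with
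$$h_0\sim k\beta r^k\quad(r\to0),\qquad F_0\sim(k\beta)^{-1}r^{-\gamma}\quad(r\to\infty).$$
It is smooth exactly when $k$ is an even integer, so the condition in Theorem \ref{th3} is a true restriction. For $k=2\ell$, the substitution $y=1-dQ$ shows that $F_{\log}$ is a dilate of $F_0$, with $U=(d-2)c_\ell^{-1/\ell}$.

\subsection{Non-radial profiles near the radial ones}

\begin{proposition}\label{p1}
Let $k>2\ell$ be even and $\beta=\frac1d+\frac1k$. For small $Y\in\Yc_k$ there is a smooth profile $F$ such that $F=1-P+o(|\xi|^k)$ with $P$ a positive definite form of degree $k$, and whose function $U$ satisfies Theorem \ref{th1}\textup{(iii)}.
\end{proposition}

Here $k\ge4$ and $\gamma>2$, so $m\le Ce^{-2|z|}$. Fix $n=d+2$. Let $H^n$ be the Sobolev space of even functions on $\Sb$, normed through spherical harmonics; we use the same symbol for the Sobolev norm of tangent fields. Let
$$\Gc=C([-\infty,+\infty];H^n),\qquad\mathcal P_k=\Yc_k\oplus\Hc_2,\qquad\mu_j=j(j+d-2).$$
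A subscript $j$ on $\sigma$, $\chi$ or $B$ denotes the component in $\Hc_j$.

\smallskip\noindent\textbf{The equations on the cylinder:} We look for $F=1/(1+h_0e^g)$ with $g\in\Gc$ small, and write
\begin{equation}\label{field}
\nabla\Kc_{F-F_0}=\nabla(r^2\chi)=r\,(B\theta+\nabla_\Sb\chi),\qquad B=\chi'+2\chi .
\end{equation}
Poisson's equation becomes
\begin{equation}\label{poi}
B'+dB+\Delta_\Sb\chi=\sigma,\qquad\sigma=\sigma(g)=F_0-F=\frac{m\,(e^g-1)}{1+(1-F_0)(e^g-1)} .
\end{equation}
Since $(\log h_0)'=1/\omega$, the equation $V\cdot\nabla\log h=1$ becomes
\begin{equation}\label{tr}
g'+\mathsf c\cdot\nabla_\Sb g=\mathsf f,\qquad\mathsf c=\frac{\nabla_\Sb\chi}{\omega+B},\qquad\mathsf f=-\frac B{\omega(\omega+B)} .
\end{equation}

On $\Hc_j$, equation \eqref{poi} is $(\pa_z+2-j)(\pa_z+d+j)\chi_j=\sigma_j$. For even $j\ge4$ we take $\chi_j=-G_j*\sigma_j$ (convolution in $z$), where
$$G_j(z)=\frac1{2j+d-2}\begin{cases}e^{(j-2)z},&z\le0,\\e^{-(j+d)z},&z\ge0.\end{cases}$$
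For $j=0$ only $B_0=\int_{-\infty}^ze^{-d(z-z')}\sigma_0\,dz'$ is needed. For $j=2$ there is an obstruction to decay, namely
$$\mathcal M(\sigma)=\int_\Rb\sigma_2\,dz\in\Hc_2 .$$
We set
$$\Xi=\int_{-\infty}^z\Big(\sigma_2-\frac{\mathcal M(\sigma)\,m}{\int_\Rb m}\Big)dz',\qquad\chi_2=\int_{-\infty}^ze^{-(d+2)(z-z')}\,\Xi\,dz'.$$
This defines a linear map $\sigma\mapsto b=(B,\nabla_\Sb\chi)$, which solves \eqref{poi} whenever $\mathcal M(\sigma)=0$. It satisfies
\begin{equation}\label{best}
\sup_ze^{|z|}\|b\|_{H^n}+\int_\Rb\|b\|_{H^{n+1}}dz\le C\sup_ze^{2|z|}\|\sigma\|_{H^n}.
\end{equation}
For $j=0,2$ this is immediate, since $\Xi=O(e^{-2|z|})$. For $j\ge4$ we have $jG_j+|G_j'|\le Ce^{-(j-2)|z|}$, which bounds the first term. The $L^1$ norm of $e^{|z|}e^{-(j-2)|z|}$ is $O(1/j)$. So Young's inequality, mode by mode, bounds $e^{|z|}b$ in $L^2(\Rb;H^{n+1})$, and this controls the second term.

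\smallskip\noindent\textbf{A fixed point problem:} Let $(\varphi,g)\in\mathcal P_k\times\Gc$ be small, and compute $\mathsf c,\mathsf f$ from $\sigma(g)$. Define $\Tc(\varphi,g)=\tilde g$ as the solution of the linear problem
$$\tilde g'+\mathsf c\cdot\nabla_\Sb\tilde g=\mathsf f,\qquad\tilde g(-\infty)=\log(1+\varphi).$$
The space $L^\infty H^n\cap L^1H^{n+1}$ is a Banach algebra. By \eqref{best}, $\mathsf c$ and $\mathsf f$ are thus smooth functions of $g$ with values in that space, vanishing at $g=0$. The usual energy estimate for transport equations gives
$$\sup_z\|\tilde g\|_{H^{n+1}}\le C(|\varphi|+\|g\|_\Gc).$$
Then $\tilde g'\in L^1H^n$, so $\tilde g\in\Gc$. The linear part of $\Tc$ is $\varphi+\Ac g$, where
$$\Ac g=-\int_{-\infty}^z\omega^{-2}B\,dz',\qquad B\text{ computed from }\sigma=mg .$$

We claim that $\Tc-(\varphi+\Ac g)$ has Lipschitz constant $O(\rho)$ on the ball of radius $\rho$. The function $J=\log(1+\varphi)+\int_{-\infty}^z\mathsf f$ depends smoothly on $(\varphi,g)$ in $L^\infty H^{n+1}$ and has the same linear part as $\Tc$. So it suffices to consider $R=\tilde g-J$. For two pairs of data, labelled $1$ and $2$,
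$$(R_1-R_2)'+\mathsf c_1\cdot\nabla_\Sb(R_1-R_2)=-(\mathsf c_1-\mathsf c_2)\cdot\nabla_\Sb\tilde g_2-\mathsf c_1\cdot\nabla_\Sb(J_1-J_2).$$
The right side is bounded in $L^1H^n$ by $C\rho$ times the distance between the data. The energy estimate in $H^n$ proves the claim.

The operator $\Ac$ acts on each $\Hc_j$ as a scalar operator $\Ac_j$ on $C([-\infty,+\infty])$. Each $\Ac_j$ is compact, by \eqref{best} and the Arzel\`a-Ascoli theorem.

\begin{lemma}[Non-degeneracy]\label{nondeg}
Let $j$ be even, and let $g\in C([-\infty,+\infty])$ be such that $g-\Ac_jg$ is constant.
\begin{itemize}
\item[(a)] If $j\ne2$ and $g(+\infty)=0$, then $g=0$.
\item[(b)] If $j=2$ and $\int_\Rb mg\,dz=0$, then $g=0$.
\end{itemize}
Furthermore:
\begin{itemize}
\item[(c)] $\Ac$ has norm less than $1$ on the functions in $\Gc$ with values in $\mathcal P_k^\perp$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) and (b) we have
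\begin{equation}\label{ode}
\chi'=B-2\chi,\qquad B'=-dB+\mu_j\chi+mg,\qquad g'=-B/\omega^2,
\end{equation}
and $B,\mu_j\chi=O(e^{-|z|})$.

(a) Put $K=F_0+d/k>0$ and $D=\omega mg-KB$. Using \eqref{id} and $\omega m'=-(1-2F_0)m$, we find
$$(\pa_z+d)(\omega mg)=Kmg-\frac{mB}\omega,\qquad(\pa_z+d)(KB)=K(\mu_j\chi+mg)-\frac{mB}\omega .$$
Therefore $D'+dD=-\mu_jK\chi$.

If $j=0$, then $D=0$ because $D$ is bounded. So $g'=-mg/(\omega K)$. The coefficient is integrable and $g(+\infty)=0$, hence $g=0$.

Let $j\ge4$. As $z\to+\infty$, the matrix of \eqref{ode} converges exponentially to a matrix with the simple eigenvalues $j-2$, $0$ and $-(j+d)$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, there is a basis of solutions asymptotic to the corresponding exponential solutions. Our solution tends to $0$. If it is nontrivial, we may normalize it so that
$$\chi\sim e^{-(j+d)z},\qquad-B\sim(j+d-2)\chi,\qquad g=O(\chi).$$
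Then $\chi$, $-B$ and $D$ are positive for large $z$. They solve
$$-\chi'=2\chi+(-B),\qquad-(-B)'=\mu_j\chi+\Big(d-\frac K\omega\Big)(-B)+\frac D\omega,\qquad-D'=\mu_jK\chi+dD .$$
The off-diagonal coefficients are nonnegative, so all three functions stay positive as $z$ decreases. Then $-\chi'\ge2\chi$ on $\Rb$, and $\chi$ is unbounded at $-\infty$. This is a contradiction.

(b) The function $\Xi=B+d\chi=\chi'+(d+2)\chi$ satisfies $\Xi'=mg$ and $|\Xi|\le Cm$. Since $\omega'\ge0$,
$$\int\frac{\chi\,\Xi}{\omega^2}=\int\chi^2\Big(\frac{d+2}{\omega^2}+\frac{\omega'}{\omega^3}\Big)\ge0 .$$
Consequently
\begin{equation}\label{h1}
\int mg^2=\int\Xi'g=\int\frac{\Xi\,(\Xi-d\chi)}{\omega^2}\le\int\frac{\Xi^2}{\omega^2}.
\end{equation}
Now let $\Xi_*=y'=k\omega m/\beta$ and $g_*=\frac k\beta(F_0-y)$. By \eqref{id},
$$\Xi_*'=mg_*,\qquad g_*'=-\Big(\frac1{\omega^2}+\frac k\beta\Big)\Xi_* .$$
Expanding the square gives
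$$m\Big(g-\frac{g_*\Xi}{\Xi_*}\Big)^2=mg^2-\Big(\frac1{\omega^2}+\frac k\beta\Big)\Xi^2-\Big(\frac{g_*\Xi^2}{\Xi_*}\Big)'.$$
We integrate over $\Rb$; the boundary terms vanish because $|\Xi|\le C\Xi_*$. Comparison with \eqref{h1} gives $\Xi=0$, so $g=0$.

(c) Let $\|g\|_\Gc\le1$ and $\Lambda=k(k+2+d)$. For $j\ge k+2$ we have $0<G_j\le G_{k+2}$, and $\int G_{k+2}=1/\Lambda$. By Minkowski's inequality, $\|\chi(z)\|_{H^n}\le(G_{k+2}*m)(z)$. We know that $m\le\frac14$. Also $y\le1-F_0$, because $\omega\le\beta$. Hence
$$\int m\,dz=\int_0^1\omega\,d(1-F_0)\le\frac1k+\frac1{2d}.$$
It follows that $\sup\|\chi\|_{H^n}\le\frac1{4\Lambda}$ and $\int\|\chi\|_{H^n}\le\frac1\Lambda(\frac1k+\frac1{2d})$. An integration by parts gives
$$\Ac g=-\frac\chi{\omega^2}+\int_{-\infty}^z\chi\,(\omega^{-2})'-2\int_{-\infty}^z\frac\chi{\omega^2}.$$
Since $\omega^{-2}$ decreases from the value $k^2$,
$$\|\Ac g\|_\Gc\le k^2\sup\|\chi\|_{H^n}+2k^2\int\|\chi\|_{H^n}\le\frac{k/4+2+k/d}{k+2+d}<1.\qedhere$$
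\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Let $\Pi_k$ be the orthogonal projection onto $\Yc_k$, and define
$$\Theta(\varphi,g)=\big(g-\Tc(\varphi,g),\ -\Pi_kg(+\infty),\ \mathcal M(\sigma(g))\big)\in\Gc\times\Yc_k\times\Hc_2 .$$
Its linear part $\Theta_0$ respects the decomposition into spherical harmonics. On the degrees $j>k$ it is $I-\Ac$, which is invertible by (c). On each degree $j\le k$ it is Fredholm of index zero, and it is injective by (a) or (b). So $\Theta_0$ is invertible.

The difference $\Theta-\Theta_0$ has Lipschitz constant $O(\rho)$ on the ball of radius $\rho$. By the contraction principle, for small $Y$ the equation $\Theta(\varphi,g)=(0,Y,0)$ has a solution
$$(\varphi,g)=\Theta_0^{-1}(0,Y,0)+O(|Y|^2).$$
The first term only involves the degrees present in $\Yc_k$. Thus $-g(+\infty)=Y+O(|Y|^2)$.

The function $g$ solves \eqref{tr}, and \eqref{poi} holds because $\mathcal M(\sigma(g))=0$. The functions $g$, $g'$ and $\nabla_\Sb g$ are continuous and $O(|Y|)$. So $F=1/(1+h_0e^g)$ is $C^1$ and $\|F-F_0\|_{X_*}\le C|Y|$.

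By \eqref{best}, the gradient field $r(B\theta+\nabla_\Sb\chi)$ is bounded, and it is $O(r^2)$ near $0$. It is odd and has divergence $F_0-F$. By Liouville's theorem it equals $\nabla\Kc_{F-F_0}$, which justifies \eqref{field}. Hence $F$ solves \eqref{prof}, with $V(0)=0$ and $\nabla V(0)=I/k$. By \eqref{pot}, $\nabla V\ge(1/k-C|Y|)I$, so $F$ is a profile.

Near the origin, $h=P+o(r^k)$ with $P=k\beta r^k(1+\varphi(\theta))$. This is a positive definite form, because $\varphi\in\mathcal P_k$ is small. Lemma \ref{gen}(iii) shows that $F$ is smooth. Finally, $\log(k\beta U)=-g(+\infty)$.
\end{proof}

\subsection{Profiles in high dimensions}

\begin{proposition}\label{p2}
Under the assumptions of Theorem \ref{th2}, there is a smooth profile with $F=1-P+o(|\xi|^k)$ and $|UP-1|\le Cd^{-1/4}$.
\end{proposition}

\begin{proof}
Let $d\ge12$, so that $3\le\gamma\le k$. In this proof constants depend only on $k$ and $M$, matrices carry the operator norm, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Bernstein's inequality on great circles gives $|\nabla P|\le C|\xi|^{k-1}$. We first claim that
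\begin{equation}\label{heat}
\big(e^{t\Delta}\langle\cdot\rangle^{-6}\big)(\xi)\le C(1+|\xi|^2+dt)^{-3}.
\end{equation}
The left side is $\mathbb E\langle\xi+\sqrt{2t}\,\mathsf N\rangle^{-6}$, where $\mathsf N=(\mathsf N_1,\mathsf N')$ is a standard Gaussian vector whose first axis is along $\xi$. Since $\mathbb E|\mathsf N'|^{-6}\le Cd^{-3}$, it is at most $\min(1,C(dt)^{-3})$. The event $\sqrt{2t}|\mathsf N_1|\ge|\xi|/2$ is independent of $\mathsf N'$ and has probability at most $Ct^3|\xi|^{-6}$. Splitting according to this event gives the bound $C|\xi|^{-6}$. This proves \eqref{heat}.

For $L\ge2$, let $\mathcal C$ be the set of Lipschitz functions $F$, invariant under the given group, with
$$F(0)=1,\qquad|F|\le L\langle\xi\rangle^{-2},\qquad|\nabla F|\le L\langle\xi\rangle^{-3}.$$
It is nonempty, convex, and compact for uniform convergence. For $F\in\mathcal C$, irreducibility gives $\nabla\Kc_F(0)=0$ and $\nabla^2\Kc_F(0)=-I/d$. Moreover $\nabla\Kc_F=\int_0^\infty e^{t\Delta}\nabla F\,dt$. By Cauchy-Schwarz, directional derivatives of order $i=1,2$ of $e^{t\Delta}f$ are bounded by $Ct^{-i/2}(e^{t\Delta}f^2)^{1/2}$. So \eqref{heat} gives
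\begin{align*}
|\nabla^2\Kc_F(\xi)|&\le CL\int_0^\infty t^{-1/2}(1+|\xi|^2+dt)^{-3/2}dt,\\
|\nabla^2\Kc_F(\xi)-\nabla^2\Kc_F(0)|&\le CL|\xi|^{1/2}\int_0^\infty t^{-3/4}(1+dt)^{-3/2}dt .
\end{align*}
With $\epsilon=CLd^{-1/4}$, the field $V=\beta\xi+\nabla\Kc_F$ therefore satisfies
\begin{equation}\label{Vd}
|\nabla V-I/k|\le\epsilon|\xi|^{1/2},\qquad|\nabla V-\beta I|\le\epsilon\langle\xi\rangle^{-2},\qquad|V-\beta\xi|\le2\epsilon .
\end{equation}

Assume that $\epsilon$ is small, and let $\Phi_t$ be the flow of $V$. By \eqref{Vd} and Gronwall's lemma, the limit \eqref{Psi} exists in $C^1_{loc}$, uniformly with respect to $F\in\mathcal C$. It satisfies $\Psi(0)=0$, $\nabla\Psi(0)=I$, and $\nabla\Psi=I+O(\epsilon)$ on the unit ball. The function $\tilde h=P\circ\Psi$ solves $V\cdot\nabla\tilde h=\tilde h$. On the unit ball, $\tilde h=(1+O(\epsilon))P$ and $|\nabla\tilde h|\le C$.

If $|\xi|\ge1$, write $\xi=\Phi_t(\eta)$ with $|\eta|=1$ and $t\ge0$. By \eqref{Vd}, $\xi=e^{\beta t}(\eta+O(\epsilon))$ and $|\nabla\Phi_{-t}(\xi)|\le Ce^{-\beta t}$. Since $\tilde h=e^t\tilde h\circ\Phi_{-t}$,
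\begin{equation}\label{hd}
\tilde h(\xi)=(1+O(\epsilon))\,|\xi|^\gamma P(\xi/|\xi|),\qquad|\nabla\tilde h(\xi)|\le C|\xi|^{\gamma-1}.
\end{equation}
These constants do not depend on $L$. We can thus fix $L$, and then $d_0$, so that $F\mapsto1/(1+\tilde h)$ maps $\mathcal C$ into itself.

This map is continuous. Indeed, uniform convergence in $\mathcal C$ implies local uniform convergence of $V$, hence of the flows and of $\Psi$. Schauder's theorem gives a fixed point. It is a profile by \eqref{Vd}, it is smooth by Lemma \ref{gen}(iii), and \eqref{hd} gives the estimate on $U$.
\end{proof}

\section{Linearized problem and bootstrap regime}\label{s3}

\subsection{Linearization}
We treat (P) and (L) together. With $\tau=T-t$ and $\lambda=\lambda(\tau)$, set
$$w(\xi,s)=\tau\,u(\lambda\xi,t),\qquad s=-\gamma\log\lambda,\qquad\Nc(f,g)=-\nabla\Kc_g\cdot\nabla f+fg .$$
Then \eqref{KS} becomes
\begin{equation}\label{w}
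\pa_sw=-\beta\xi\cdot\nabla w+a\big(\Nc(w,w)-w\big)+\nu\Delta w .
\end{equation}
In case (P), $a=1$ and $\nu=e^{-(1-2\beta)s}$. In case (L), $a=(1-\frac1{\ell|\log\tau|})^{-1}$ and $\nu=a|\log\tau|^{-1/\ell}$. In both cases $a\to1$ and $\nu\to0$. This choice of $s$ keeps the coefficient of the unbounded operator $\xi\cdot\nabla$ constant.

Given a reference function $\bar w$, let $E$ be the right side of \eqref{w} evaluated at $\bar w$, minus $\pa_s\bar w$. The difference $\vep=w-\bar w$ solves
\begin{equation}\label{eps}
\pa_s\vep=-\beta\xi\cdot\nabla\vep+a\big(\Nc(\vep,\bar w)+\Nc(\bar w,\vep)+\Nc(\vep,\vep)-\vep\big)+\nu\Delta\vep+E .
\end{equation}
For the functions $\bar w$ of Theorem \ref{th4}, $E=\nu\Delta F$ in case (P) and $E=0$ in case (L). Lemma \ref{ref} below shows that $\bar w\to F$ in every $X^n$ in case (L). The limiting linear operator is
$$\Ls f=-V\cdot\nabla f+(2F-1)f-\nabla\Kc_f\cdot\nabla F .$$
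We fix $N$ with $(N-2)c_0\ge24$.

\subsection{Spectral properties}

\begin{lemma}\label{spec}
$\Ls$ generates a strongly continuous semigroup on $X^{N-2}$. There are $\delta>0$ and a finite-rank projection $\Pi$ commuting with it such that
$$\|e^{s\Ls}(1-\Pi)\|\le Ce^{-2\delta s},$$
and the eigenvalues of $\Ls$ on $\operatorname{Ran}\Pi$ have nonnegative real parts.
\end{lemma}

\begin{proof}
Let $n=N-2$. All derivatives of $V$ of order at least one are bounded. So $-V\cdot\nabla$ generates the group $f\mapsto f\circ\Phi_{-s}$ on $X^n$, and the other terms of $\Ls$ are bounded operators. Let $J_\epsilon$ be a standard mollifier, and write $\Ls=\Ls_0+\Ls_1$ with
$$\Ls_0f=-V\cdot\nabla f-f+2F(f-J_\epsilon f),\qquad\Ls_1f=2FJ_\epsilon f-\nabla\Kc_f\cdot\nabla F .$$
By \eqref{pot}, $\Ls_1$ maps $X^n$ to $X^{n+1}$. Approximating $F$ by compactly supported functions and using Rellich's theorem, we see that $\Ls_1$ is compact on $X^n$.

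Let $f=e^{s\Ls_0}f_0$. Recall that $\nabla\cdot V\le d\beta$ and $0<F\le1$. By \eqref{leib} and interpolation,
\begin{align*}
\frac d{ds}\|f\|_p&\le-\tfrac14\|f\|_p+2\epsilon\|\nabla f\|_p,\\
\frac d{ds}\|\nabla^nf\|_p&\le(4-nc_0)\|\nabla^nf\|_p+C\|f\|_{X^{n-1}}\le-\|\nabla^nf\|_p+C_1\|f\|_p,
\end{align*}
with $C_1$ independent of $\epsilon$. For small $\epsilon$, the equivalent norm $\|f\|_p+(8C_1)^{-1}\|\nabla^nf\|_p$ thus decays exponentially.

A compact perturbation of the generator does not change the essential growth bound \cite[Proposition IV.2.12]{EN}. So that bound is negative for $e^{s\Ls}$. For such a semigroup, the spectrum of the generator in $\{\operatorname{Re}\ge0\}$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Theorem V.3.7]{EN}.
\end{proof}

We decrease $\delta$ so that $\delta\le\frac12$, and so that $\delta\le1-2\beta$ in case (P). On $\operatorname{Ran}\Pi$ we choose a Euclidean norm such that
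\begin{equation}\label{ip}
\langle\Ls v,v\rangle\ge-\tfrac\delta2|v|^2 .
\end{equation}
By density, there is a space $Z\subset C_c^\infty$ on which $\Pi$ is a bijection onto $\operatorname{Ran}\Pi$.

\subsection{Existence of solutions in the bootstrap regime}

\begin{definition}[Bootstrap regime]
Given $A\ge1$, $\mu>0$ and $s\ge s_0$, let $\Sc_A(s)$ be the set of $\vep\in X^N$ with
$$|\Pi\vep|\le\mu e^{-\delta(s-s_0)},\qquad\|\vep\|_{X^N}\le A\mu e^{-\delta(s-s_0)} .$$
\end{definition}

Let $\|\psi\|_{X^N}\le\mu$. For $v\in\operatorname{Ran}\Pi$ with $|v|\le\mu$, we consider the initial data
\begin{equation}\label{data}
\vep(s_0)=\psi+\zeta,\qquad\zeta=(\Pi|_Z)^{-1}(v-\Pi\psi).
\end{equation}
They satisfy $\Pi\vep(s_0)=v$ and $\|\zeta\|_{X^N}+\|\vep(s_0)\|_{X^N}\le C\mu$. We choose $A$ large, then $\mu$ small, then $s_0$ large.

\begin{proposition}[Existence of solutions in $\Sc_A$]\label{p3}
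For every such $\psi$ there is $v$ such that the solution of \eqref{eps} with data \eqref{data} lies in $\Sc_A(s)$ for all $s\ge s_0$.
\end{proposition}

This follows from the next statement, which is proved in Section \ref{s44}.

\begin{proposition}[Reduction to a finite-dimensional problem]\label{p4}
Suppose that the solution with data \eqref{data} lies in $\Sc_A(s)$ for $s\in[s_0,s_1]$. Then
$$\|\vep(s_1)\|_{X^N}\le\tfrac A2\mu e^{-\delta(s_1-s_0)}.$$
If moreover $|\Pi\vep(s_1)|=\mu e^{-\delta(s_1-s_0)}$, then $e^{2\delta(s-s_0)}|\Pi\vep(s)|^2$ has a positive derivative at $s_1$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p3}]
The solution can be continued as long as it stays in $\Sc_A$. Suppose that for every $v$ it leaves $\Sc_A$ at a finite time $s_1(v)$. By Proposition \ref{p4}, it leaves transversally through the constraint on $\Pi\vep$. So $s_1$ is continuous, and $s_1(v)=s_0$ when $|v|=\mu$. Then
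$$v\mapsto e^{\delta(s_1(v)-s_0)}\,\Pi\vep(s_1(v))$$
is a continuous retraction of a closed ball onto its boundary, which is impossible.
\end{proof}

\section{Control of the solution in the bootstrap regime}\label{s4}

\subsection{Energy estimate at top order}
In the next lemma $\bar w$ is an arbitrary reference function. It matters that $\eta_n$ does not depend on it.

\begin{lemma}\label{top}
For each $n\ge3$ there is $\eta_n>0$, depending only on $n$ and $d$, with the following property. Let $\vep$ solve \eqref{eps} on an interval where $0<a\le2$, $\nu\ge0$, $\bar w$ is bounded in $X^{n+2}$, and, for some $c>0$,
$$\beta I+a\nabla^2\Kc_{\bar w}\ge cI,\qquad nc\ge4+4\|\bar w\|_\infty,\qquad\|\nabla^2\Kc_\vep\|_\infty\le\eta_n .$$
Then
$$\frac d{ds}\|\nabla^n\vep\|_p\le-\|\nabla^n\vep\|_p+C\|\vep\|_p+\|\nabla^nE\|_p,$$
where $C$ depends only on $n$, $d$ and the bound on $\bar w$.
\end{lemma}

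\begin{proof}
Apply $\nabla^n$ to \eqref{eps} and test with $|\nabla^n\vep|^{p-2}\nabla^n\vep$. A cut-off at infinity justifies the integrations by parts. The viscous term has a good sign because $p\ge2$.

The other linear terms are
$$-\bar V\cdot\nabla\vep+a(2\bar w-1)\vep-a\nabla\Kc_\vep\cdot\nabla\bar w,\qquad\bar V=\beta\xi+a\nabla\Kc_{\bar w}.$$
By \eqref{leib} and \eqref{pot}, their contribution to $\frac d{ds}\|\nabla^n\vep\|_p$ is at most
$$\big(\tfrac34+4\|\bar w\|_\infty-nc\big)\|\nabla^n\vep\|_p+C\|\vep\|_{X^{n-1}}\le-2\|\nabla^n\vep\|_p+C\|\vep\|_p,$$
where the last step uses interpolation.

Since $\vep=-\Delta\Kc_\vep$,
$$\nabla^n\Nc(\vep,\vep)=-\nabla\Kc_\vep\cdot\nabla\nabla^n\vep+\sum_{i=0}^n\nabla^i\nabla^2\Kc_\vep*\nabla^{n-i}\vep .$$
We integrate the first term by parts. For the sum we use \eqref{pot} and Moser's inequality
$$\|\nabla^if*\nabla^{n-i}g\|_p\le C_n\big(\|f\|_\infty\|\nabla^ng\|_p+\|g\|_\infty\|\nabla^nf\|_p\big).$$
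The total contribution is at most $C_{n,d}\|\nabla^2\Kc_\vep\|_\infty\|\nabla^n\vep\|_p$. We take $\eta_n=1/C_{n,d}$.
\end{proof}

\subsection{The Type I-Log solution in high norms}

\begin{lemma}\label{ref}
In case \textup{(L)}, $\bar w(s)\to F$ in $X^n$ for every $n$.
\end{lemma}

\begin{proof}
The initial datum of $\bar u$ lies in $X^\infty$, so $\bar u(t)\in X^\infty$ for all $t<T$. The function $f=\bar w-F$ solves \eqref{eps} with reference function $F$ and error
$$E_F=(a-1)\big(\Nc(F,F)-F\big)+\nu\Delta F,$$
which tends to $0$ in every $X^n$. By \eqref{nnz}, $\|f\|_\infty\to0$. Since $f$ is radial,
$$|\nabla\Kc_f|\le|\xi|\,\|f\|_\infty,\qquad\|\nabla^2\Kc_f\|_\infty\le C\|f\|_\infty .$$
The $L^p$ energy estimate gives
$$\frac d{ds}\|f\|_p\le\big(\tfrac34-a+C\|f\|_\infty\big)\|f\|_p+C\|f\|_\infty\big(\|F\|_p+\big\||\xi|\nabla F\big\|_p\big)+\|E_F\|_p .$$
The explicit profile satisfies $|\xi||\nabla F|\le C\langle\xi\rangle^{-2}\in L^p$. Hence $\|f\|_p\to0$. For each large $n$, Lemma \ref{top} applies at late times with $c=c_0/2$, and gives $\|\nabla^nf\|_p\to0$.
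\end{proof}

\subsection{Estimate for the outer region}
To reach the final profile we rescale around points close to the origin, as in \cite{HV,NNZ}. Explicit barriers then absorb the nonlocal drift. Let $\lambda^{-1}$ denote the inverse function of $\lambda$ near $0$.

\begin{lemma}\label{outer}
Let $u\ge0$ be an integrable solution on $[0,T)$ with $w(s)\to F$ in $X_*$. Then the origin is the only blowup point, $u(t)\to u^*$ locally uniformly away from it, and
$$u^*(x)\sim\frac{U(x/|x|)}{\lambda^{-1}(|x|)}\quad\text{as }x\to0 .$$
\end{lemma}

\begin{proof}
The origin is a blowup point because $w(\xi_0,s)\to1$. For $t_0$ close to $T$, put $\tau_0=T-t_0$, $\lambda_0=\lambda(\tau_0)$, and
$$v(\xi,t')=\tau_0\,u(\lambda_0\xi,t_0+\tau_0t'),\qquad0\le t'<1 .$$
Then $v>0$ solves
$$\pa_{t'}v+b\cdot\nabla v=\nu_0\Delta v+v^2,$$
where $b=\tau_0\lambda_0^{-1}\nabla\Kc_u$, and $\nu_0=\tau_0/\lambda_0^2\to0$ as $t_0\to T$. By \eqref{pot}, $\|\nabla\Kc_u\|_\infty\le C\lambda/\tau\le C\,d\lambda/d\tau$. So
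$$\varrho(t'):=\int_0^{t'}\|b\|_\infty\le L,$$
with $L$ independent of $t_0$. Choose $R_0$ such that $w\le\frac14$ for $|\xi|\ge R_0$ at all late times. Since $\lambda(\tau)\le\lambda_0$, we have $v\le\frac1{4(1-t')}$ for $|\xi|\ge R_0$.

Let $|\xi_1|\ge R_0+L+2$. Let $\mathbb B$ be the ball of radius $L+2$ about $\xi_1$, and let $v_-$ and $v_+$ be the infimum and supremum of $v(\cdot,0)$ on $\mathbb B$. Take a smooth nonincreasing $\phi_0$, equal to $1$ on $[0,L+1]$ and to $0$ on $[L+2,\infty)$, and put
$$\phi(\xi,t')=\phi_0\big(|\xi-\xi_1|+\varrho(t')\big).$$
Then $\phi=1$ near $\xi_1$, $\phi=0$ on $\pa\mathbb B$, $\pa_{t'}\phi+b\cdot\nabla\phi\le0$, and $|\nabla\phi|+|\Delta\phi|\le C$.

The function $v_-(\phi-C\nu_0t')$ is a subsolution of the linear equation obtained by dropping $v^2$. For an upper barrier, let $0<M\le1/v_+-2$ and $q=2(1-t')+M\phi^2$. Then
$$\pa_{t'}q+b\cdot\nabla q\le-2,\qquad\nu_0\big(\Delta q-2|\nabla q|^2/q\big)-1\ge-C\nu_0M-1 .$$
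So $1/q$ is a supersolution of the equation for $v$ as soon as $C\nu_0M\le1$. It lies above $v$ at $t'=0$ and on $\pa\mathbb B$. By comparison,
\begin{equation}\label{bar}
v_-(1-C\nu_0)\le v(\xi_1,t')\le1/M\qquad(0\le t'<1).
\end{equation}

Taking $M=2$ gives $u\le1/(2\tau_0)$ for $|x|\ge(R_0+L+2)\lambda_0$ and $t_0\le t<T$. Thus $u$ is bounded outside every neighbourhood of the origin. By conservation of mass, so is $\nabla\Kc_u$. Parabolic H\"older estimates give the limit $u^*$.

Now fix a large $R$. Given a small $x=|x|\theta$, choose $t_0$ with $R\lambda_0=|x|$, and take $\xi_1=R\theta$. As $x\to0$, the numbers $v_-$ and $v_+$ differ by $o(1)$ from $\inf_{\mathbb B}F$ and $\sup_{\mathbb B}F$. So $M=1/v_+-2$ stays bounded and is admissible. By Lemma \ref{gen}(i) and \eqref{bar},
$$\lim_{R\to\infty}\ \limsup_{x\to0}\big|R^\gamma\tau_0\,u^*(x)-U(\theta)\big|=0 .$$
For fixed $R$ we have $R^\gamma\tau_0\sim\lambda^{-1}(|x|)$ in both cases, which proves the lemma.
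\end{proof}

\subsection{Proof of Proposition \ref{p4} and of the theorems}\label{s44}

\begin{proof}[Proof of Proposition \ref{p4}]
Constants $C$ in this proof do not depend on $A$, $\mu$ or $s_0$. By Lemma \ref{ref} and the choice of $\delta$, we can take $s_0$ so large that, for $s\ge s_0$,
$$|a-1|+\nu+\|\bar w-F\|_{X^{N+2}}\le\mu,\qquad\|E\|_{X^N}\le\mu^2e^{-\delta(s-s_0)} .$$
Write \eqref{eps} as $\pa_s\vep=\Ls\vep+R$, where
\begin{align*}
R={}&(a-1)\big(\Nc(\vep,F)+\Nc(F,\vep)-\vep\big)\\
&+a\big(\Nc(\vep,\bar w-F)+\Nc(\bar w-F,\vep)+\Nc(\vep,\vep)\big)+\nu\Delta\vep+E .
\end{align*}
By \eqref{pot}, $\Nc$ is bounded from $X^N\times X^N$ to $X^{N-2}$. On $[s_0,s_1]$ we therefore have
\begin{equation}\label{R}
\|R(s)\|_{X^{N-2}}\le CA^2\mu^2e^{-\delta(s-s_0)} .
\end{equation}
Integration along the characteristics of $V$ shows that $\vep$ satisfies Duhamel's formula in $X^{N-2}$. We estimate $(1-\Pi)\vep$ by Lemma \ref{spec} and $\Pi\vep$ by the definition of $\Sc_A$. If $A^2\mu\le1$, this gives
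$$\|\vep(s)\|_{X^{N-2}}\le C\mu e^{-\delta(s-s_0)} .$$

For small $\mu$ we have $\|\bar w\|_\infty\le2$ and $\|\nabla^2\Kc_\vep\|_\infty\le CA\mu\le\eta_N$. So Lemma \ref{top} applies with $n=N$ and $c=c_0/2$. Integrating it, and using $\delta\le\frac12$, we obtain
$$\|\vep(s)\|_{X^N}\le C\mu e^{-\delta(s-s_0)} .$$
The first assertion follows by choosing $A\ge2C$.

Finally, $\frac d{ds}\Pi\vep=\Ls\Pi\vep+\Pi R$. At a time when the constraint on $\Pi\vep$ is saturated, \eqref{ip} and \eqref{R} give
$$\frac d{ds}\Big(e^{2\delta(s-s_0)}|\Pi\vep|^2\Big)\ge\delta\mu^2-CA^2\mu^3>0$$
for small $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Let $s_0=-\gamma\log\lambda(T)$ and $\psi=w_0-\bar w(s_0)$. For small $T$ we have $\|\psi\|_{X^N}\le2\mu$. Proposition \ref{p3}, with $2\mu$ in place of $\mu$, gives $\zeta$ and the bound $\|w-\bar w\|_{X^N}=O(e^{-\delta s})$. This is the stated rate, after halving $\delta$ in case (L).

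The functions in $Z$ are supported in a fixed ball, on which $F$ has a positive lower bound. So $w_0\ge0$ implies $w_0+\zeta\ge0$ if $\mu_0$ is small. The last assertions follow from Lemma \ref{outer}. Indeed, $\lambda^{-1}(r)=r^\gamma$ in case (P). In case (L), $\lambda^{-1}(r)\sim r^2(2|\log r|)^{-1/\ell}$ and $U=(d-2)c_\ell^{-1/\ell}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Let $F$ be the smooth profile of Proposition \ref{p1} or Proposition \ref{p2}. In both cases $\beta<\frac12$. Apply Theorem \ref{th4} with $w_0=\vartheta_LF$, where $\vartheta_L$ is a smooth cut-off at a sufficiently large scale $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
A smooth profile is attained by Theorem \ref{th4}. Conversely, assume that $F$ is outgoing and that $w(s)\to F$ in $X_*$. Fix any $n\ge3$ with $nc_0/2\ge8+4\|F\|_\infty$.

Cut-off and mollification approximate $F$ in $L^p\cap C_b^{1/4}$. By \eqref{pot}, there is thus a time-independent $\bar w\in C_c^\infty$ with
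$$\|F-\bar w\|_\infty\le1,\qquad\|\nabla^2\Kc_{F-\bar w}\|_\infty\le\tfrac12\min(\eta_n,c_0).$$
Its error $E$ is bounded in $X^n$, and $\vep=w-\bar w$ is bounded in $L^p$. At late times, Lemma \ref{top} applies with $c=c_0/2$. It shows that $w$ stays bounded in $X^n$.

Since $n$ can be arbitrarily large, $F\in X^\infty$, and $w\to F$ in every $X^n$ by interpolation. Integrating \eqref{w} over $[s,s+1]$ and letting $s\to\infty$ gives \eqref{prof}. So $F$ is a smooth profile. The formula for $\beta$ is Lemma \ref{gen}(ii).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ama} D. Amadori, Unstable blow-up patterns, \emph{Differential Integral Equations} 8 (1995).
\bibitem{BZ} X. Bai and M. Zhou, Exact blow-up profiles for the parabolic-elliptic Keller-Segel system in dimensions $N\ge3$, arXiv:2406.07201.
\bibitem{BCKSV} M. P. Brenner, P. Constantin, L. P. Kadanoff, A. Schenkel and S. C. Venkataramani, Diffusion, attraction and collapse, \emph{Nonlinearity} 12 (1999).
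\bibitem{BK} J. Bricmont and A. Kupiainen, Universality in blow-up for nonlinear heat equations, \emph{Nonlinearity} 7 (1994).
\bibitem{BDPM} F. Buseghin, J. D\'avila, M. del Pino and M. Musso, Finite-time blow-up for the three dimensional axially symmetric Keller-Segel system, arXiv:2508.08103.
\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani, Non-radial implosion for compressible Euler and Navier-Stokes in $\mathbb T^3$ and $\Rb^3$, arXiv:2310.05325.
\bibitem{CS} L. D. Chabi and Ph. Souplet, Sharp macroscopic blow-up behavior for the parabolic-elliptic Keller-Segel system in dimensions $n\ge3$, arXiv:2601.14469.
\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.
\bibitem{CGM} C. Collot, T. Ghoul and N. Masmoudi, Singularity formation for Burgers' equation with transverse viscosity, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
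\bibitem{CGMN} C. Collot, T. Ghoul, N. Masmoudi and V. T. Nguyen, Collapsing-ring blowup solutions for the Keller-Segel system in three dimensions and higher, \emph{J. Funct. Anal.} 285 (2023).
\bibitem{CZ} C. Collot and K. Zhang, On the stability of Type I self-similar blowups for the Keller-Segel system in three dimensions and higher, arXiv:2406.11358.
\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.
\bibitem{GMS} Y. Giga, N. Mizoguchi and T. Senba, Asymptotic behavior of type I blowup solutions to a parabolic-elliptic system of drift-diffusion type, \emph{Arch. Ration. Mech. Anal.} 201 (2011).
\bibitem{GS} I. Glogi\'c and B. Sch\"orkhuber, Stable singularity formation for the Keller-Segel system in three dimensions, \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem{HMV} M. A. Herrero, E. Medina and J. J. L. Vel\'azquez, Self-similar blow-up for a reaction-diffusion system, \emph{J. Comput. Appl. Math.} 97 (1998).
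\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez, Blow-up behaviour of one-dimensional semilinear parabolic equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993).
\bibitem{HNS} T. Y. Hou, V. T. Nguyen and P. Song, Axisymmetric type II blowup solutions to the three-dimensional Keller-Segel system, arXiv:2502.19775.
\bibitem{HQSW} T. Y. Hou, X. Qin, P. Song and Z. Wang, On the stability of Type II blowup for the Keller-Segel system in high dimensions, arXiv:2609.16467.
\bibitem{KS} E. F. Keller and L. A. Segel, Initiation of slime mold aggregation viewed as an instability, \emph{J. Theoret. Biol.} 26 (1970).
\bibitem{LSZ} T. Li, Y. Sun and K. Zhang, Nonradial stability of an infinite family of self-similar blow-up profiles for the three-dimensional Keller-Segel equation, arXiv:2609.06479.
\bibitem{LZ} Z. Li and T. Zhou, Nonradial stability of self-similar blowup to Keller-Segel equation in three dimensions, arXiv:2501.07073.
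\bibitem{LWZ} J. Liu, Y. Wang and T. Zhou, Finite time blowup for Keller-Segel equation with logistic damping in three dimensions, arXiv:2504.12231.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid II: singularity formation, \emph{Ann. of Math.} 196 (2022).
\bibitem{MZ} F. Merle and H. Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$, \emph{Duke Math. J.} 86 (1997).
\bibitem{NNZ} V. T. Nguyen, N. Nouaili and H. Zaag, Construction of type I-Log blowup for the Keller-Segel system in dimensions 3 and 4, arXiv:2309.13932.
\bibitem{NWZ} V. T. Nguyen, Z.-A. Wang and K. Zhang, Infinitely many self-similar blow-up profiles for the Keller-Segel system in dimensions 3 to 9, arXiv:2503.02263.
\bibitem{SW} Ph. Souplet and M. Winkler, Blow-up profiles for the parabolic-elliptic Keller-Segel system in dimensions $n\ge3$, \emph{Comm. Math. Phys.} 367 (2019).
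\bibitem{St} S. Sternberg, Local contractions and a theorem of Poincar\'e, \emph{Amer. J. Math.} 79 (1957).
\bibitem{Vel} J. J. L. Vel\'azquez, Classification of singularities for blowing up solutions in higher dimensions, \emph{Trans. Amer. Math. Soc.} 338 (1993).
\end{thebibliography}

\end{document}
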